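# SCHUR DUALITY FOR TOROIDAL QUANTUM GROUPS OF TYPES D AND E

Claude

*Autonomous unpublished manuscript*

Varagnolo and Vasserot [VV] related modules over Cherednik's double affine Hecke algebra to modules over the toroidal quantum group of type $A$. Their modules have trivial central charge and finitely many weights. We call such modules *bounded*. Toroidal quantum groups exist in all simply laced types [GKV], but the functor of [VV] needs the vector representation and the rotation of a cyclic diagram. In this paper we find the duality in types $D$ and $E$ and classify the simple bounded modules (theorem 7.1). The Dynkin diagram is now a star with three arms. We prove that a dominant weight is the highest weight of a bounded module if and only if it is supported on the three ends and the centre of the star. The simple modules with such a highest weight correspond to those of a tensor product of four spherical double affine Hecke algebras. Their parameters are the periods of the tubes of the affine quiver. None of this is visible at $q=1$, where every dominant weight occurs. We assume that $q$ is transcendental, and the second statement is not proved for the regular weights of $D_4$.

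Highest weight modules are studied in all types in [N], [H1] and [Ne]. Bounded modules belong instead to Hernandez's programme [H2] of extending Kashiwara's level zero theory [K] to toroidal algebras. Mansuy [M] constructed examples from monomial crystals, in type $A_{2r+1}$ for the two ends and the middle node. We know of no earlier duality or classification in types $D$ and $E$, and of no earlier non-trivial example in type $E_8$. Several ideas are borrowed: the braid action on monomials from [Ch], the argument of 2.5 from [K], and the use of tensor products to produce Macdonald operators from [FFJMM]. The twist in section 4 is a geometric form of tensoring with the prefundamental modules of [HJ].

## 1. The spherical toroidal Hecke algebra.

Fix a transcendental number $q\in\mathbb C$. Let $R\subset\mathbb C$ be the localization of $\mathbb Q[q]$ at $(q-1)$.

**1.1.** Fix integers $l\ge0$, $p\ge1$ and put $x=q^{2p}$. Let $\ddot{\mathbf H}$ be the toroidal Hecke algebra of type $\mathfrak{gl}(l)$ of [VV, 1.1], with parameters $q$, $x$ and $y=1$. It has the basis $Y^\nu T_wX^\mu$, where $\mu,\nu\in\mathbb Z^l$ and $w\in\mathfrak S_l$. Let $\mathbf e$ be the idempotent of the finite Hecke algebra with $T_a\mathbf e=q^2\mathbf e$.

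**Definition.** *The spherical algebra is $\mathbf S_l(x)=\mathbf e\ddot{\mathbf H}\mathbf e$.*

The polynomial representation [C] embeds $\mathbf S_l(x)$ in the algebra of difference operators with coefficients in $\mathbb C(Y_1,\dots,Y_l)$. Write $\Gamma_a$ for the shift $Y_a\mapsto xY_a$. Symmetric functions of $Y$ act by multiplication. Up to scalars, the elementary symmetric functions of $X$ act by the Macdonald operators
$$\mathrm M_k=q^{k(k-1)}\sum_{|J|=k}\ \prod_{a\in J,\,a'\notin J}\kappa(Y_a/Y_{a'})\prod_{a\in J}\Gamma_a,\qquad \kappa(u)=\frac{q^2u-1}{u-1}.$$
The substitutions $\Gamma_a\mapsto cY_a^n\Gamma_a$ preserve $\mathbf S_l(x)$. They come from the automorphisms $Q\mapsto cY_1^nQ$ of the presentation [VV, 1.3].

**1.2.** Let $\mathbf S^{++}$ be the subalgebra generated by the $\mathrm M_k$ and the symmetric polynomials in $Y$. It is bigraded. For generic parameters the next statement is in [SV].

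**Lemma.** *$\mathbf S^{++}$ has the bigraded dimension of $\mathbb C[X_1,\dots,X_l,Y_1,\dots,Y_l]^{\mathfrak S_l}$. Together with $\mathrm M_l^{-1}$ and $(Y_1\cdots Y_l)^{-1}$ it generates $\mathbf S_l(x)$.*

*Proof.* By [VV, 1.3], the basis elements with $\mu,\nu\in\mathbb N^l$ span a subalgebra $\ddot{\mathbf H}^{++}$. It is defined over $R$, as is $\mathbf e$. Hence $\mathbf e\ddot{\mathbf H}^{++}\mathbf e$ has the stated dimension. It contains $\mathbf S^{++}$, and with the two inverses it generates $\mathbf S_l(x)$.

Some polynomial $P_n$ in the $\mathrm M_k$ specializes to $\sum_a\Gamma_a^n$ at $q=1$. Then $[P_n,\sum_aY_a^r]/(q-1)$ specializes to $2pnr\sum_aY_a^r\Gamma_a^n$. These power sums generate the diagonal invariants. So $\mathbf S^{++}$ has at least the stated dimension, and it equals $\mathbf e\ddot{\mathbf H}^{++}\mathbf e$. ∎

## 2. Bounded modules over the toroidal quantum group.

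**2.1.** Let $\mathfrak g$ be of type $D$ or $E$, with set of nodes $I$ and Weyl group $W$. Let $(a_{ij})$ be the affine Cartan matrix, indexed by $\hat I=I\cup\{0\}$, and let $\delta=\sum\delta_j\alpha_j$ be the minimal imaginary root. A weight is an element $\mu\in\mathbb Z^{\hat I}$, viewed as the linear form $\mu(\alpha_j)=\mu_j$. Roots define weights through the Cartan form. The weights with $\mu(\delta)=0$ form the weight lattice $P$ of $\mathfrak g$. Put $C_{jj}(q)=q+q^{-1}$, and $C_{ij}(q)=a_{ij}$ for $i\ne j$.

**Definition.** *The toroidal quantum group with trivial central charge, $\mathbf U$, is generated by commuting elements $K_j^{\pm1}$, $h_{j,r}$ $(r\neq0)$ and by the coefficients of $e_j(z)=\sum_{r\in\mathbb Z} e_{j,r}z^{-r}$ and $f_j(z)=\sum_{r\in\mathbb Z} f_{j,r}z^{-r}$, for $j\in\hat I$. Put*
$$\psi_j^\pm(z)=K_j^{\pm1}\exp\Big(\pm\sum_{r>0}(q^r-q^{-r})h_{j,\pm r}z^{\mp r}/r\Big).$$
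*The relations are $\prod_jK_j^{\delta_j}=1$ and*
$$K_if_j(z)K_i^{-1}=q^{-a_{ij}}f_j(z),\qquad[h_{i,r},f_j(z)]=-C_{ij}(q^r)z^rf_j(z),\tag{2.1.1}$$
$$(z-q^{-a_{ij}}w)f_i(z)f_j(w)=(q^{-a_{ij}}z-w)f_j(w)f_i(z),\tag{2.1.2}$$
$$(q-q^{-1})[e_i(z),f_j(w)]=\delta_{ij}\,\delta(z/w)\,(\psi_i^+(z)-\psi_i^-(z)),\tag{2.1.3}$$
*together with (2.1.1) and (2.1.2) for the $e$'s, with $a_{ij}$ and $C_{ij}$ negated, and Drinfeld's Serre relations.*

We have $\mathbf U=\mathbf U^-\mathbf U^0\mathbf U^+$, where $\mathbf U^-$ is generated by the $f$'s. The algebra is graded by the affine root lattice and by the sum of the indices $r$. The zero modes generate a quotient $\mathbf U^h$ of the quantum loop algebra of $\mathfrak g$. Let $\varsigma$ be the automorphism which fixes $\mathbf U^0$ and sends $f_{j,r}$ to $f_{j,r+1}$ and $e_{j,r}$ to $e_{j,r-1}$.

**2.2.** A *divisor* is an element of the group ring $\mathbb Z[\mathbb C^\times]$. We write $(b)$ for the point $b$, and $\mathbf q=(q)$. A *monomial* is an $\hat I$-tuple $m$ of divisors. It defines the values
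$$h_{j,r}\mapsto\sum_bm_j(b)\,b^r,\qquad\psi_j^\pm(z)\mapsto\psi^m_j(z)=\prod_b\theta(z/b)^{m_j(b)},\qquad\theta(z)=\frac{qz-1}{z-q}.$$

The matrices $C(q^r)$ are invertible. So suitable linear combinations $P_{j,r}$ of the $h_{i,r}$ satisfy
$$[P_{j,r},f_i(z)]=\delta_{ij}z^rf_i(z),\qquad[P_{j,r},e_i(z)]=-\delta_{ij}z^re_i(z).\tag{2.2.1}$$

**Remark.** Take a non-zero matrix coefficient of $f_{j_1}(z_1)\cdots f_{j_N}(z_N)$ from an eigenvector with monomial $m$ to an eigencovector with monomial $m'$. By (2.2.1), the power sums in the variables of each colour act on it by scalars. Hence $m-m'=C(\mathbf q)n$ for a unique tuple $n$ of effective divisors. A function symmetric in each colour and regular at $n$ acts on the coefficient by its value at $n$.

**2.3.** A module is *bounded* if it is a finite sum of weight spaces $M_\mu=\{v: K_jv=q^{\mu_j}v\}$, $\mu\in P$. It is then integrable, so its set of weights is stable under $W$.

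Let $\Pi\subset P$ be finite and $W$-stable. The modules with weights in $\Pi$ are the modules over a quotient $\mathbf U_\Pi$ of $\mathbf U$, which contains idempotents $1_\mu$ for $\mu\in\Pi$. Let $\lambda\in P$ be dominant, i.e. $\lambda_i\ge0$ for $i\in I$. When $\Pi$ is the set of weights of the simple $\mathfrak g$-module with highest weight $\lambda$, we write $\mathbf U_\lambda=\mathbf U_\Pi$ and put
$$\mathbf W_\lambda=\mathbf U_\lambda1_\lambda,\qquad\mathbf A_\lambda=1_\lambda\mathbf U_\lambda1_\lambda,\qquad\mathbf A^+_\lambda=1_\lambda\mathbf U^-\mathbf U^01_\lambda .$$
A $\mathbf U_\lambda$-module $M$ with $M_\lambda\ne0$ is said to have *highest weight* $\lambda$. Such a module exists if and only if $\mathbf A_\lambda\neq0$.

**2.4.** We use the following facts on global Weyl modules of quantum loop algebras ([CP], [BN]). Let $v$ be a vector of dominant weight $\lambda$ in an integrable module, killed by the raising Drinfeld currents. Then the loop Cartan elements of the node $i$ act on $v$ as the power sums in $\lambda_i$ invertible variables. In the global Weyl module they satisfy no other relation.

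**Lemma.** *Let $M$ be bounded, $\mu_j=n\geq0$ and $M_{\mu+\alpha_j}=0$. On $M_\mu$ the $h_{j,r}$ act as power sums in $n$ invertible variables. The map $f_{j,0}^n:M_\mu\to M_{s_j\mu}$ is bijective, and on $M_\mu$*
$$h_{i,r}\,f_{j,0}^n=f_{j,0}^n\,\big(h_{i,r}-q^rC_{ij}(q^r)h_{j,r}\big).\tag{2.4.1}$$

*Proof.* Only the formula needs a proof. For $i=j$ it suffices to check it in the global Weyl module of type $\mathfrak{sl}(2)$, hence in its simple quotients. There it is the usual formula for the lowest $\ell$-weight. For $i\ne j$, use that $h_{i,r}-C_{ij}(q^r)h_{j,r}/C_{jj}(q^r)$ commutes with $f_j(z)$. ∎

For $\mu\in W\lambda$ let $\mathcal M(\mu)$ be the set of characters of $\mathbf U^01_\mu\subset\mathbf U_\lambda$. By the lemma this algebra is finitely generated, so $\mathcal M(\mu)\neq\emptyset$ if $\mathbf A_\lambda\ne0$. The set $\mathcal M(\mu)$ consists of monomials and is stable under multiplication by every $(b)$. The lemma also gives:

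**(2.4.2)** *Let $m\in\mathcal M(\mu)$. If $\mu_j\ge0$ then $m_j$ is effective, and if $\mu_j\le0$ then $-m_j$ is effective. If $\mu_j\geq0$, the map*
$$B_j(m)_i=m_i-\mathbf q\,C_{ij}(\mathbf q)\,m_j$$
*is a bijection $\mathcal M(\mu)\to\mathcal M(s_j\mu)$.*

A composite of these bijections and their inverses is called a *transport*. We call $\lambda$ *singular* if $\lambda_j=0$ for some $j\in I$.

**Corollary.** *If $\lambda$ is singular, then $h_{0,r}1_\lambda$ is a linear combination of the $h_{i,r}1_\lambda$, $i\in I$. In particular, for a fundamental weight, $\mathcal M(\varpi_i)$ is empty or a single $\mathbb C^\times$-orbit.*

*Proof.* Suppose $\lambda_j=0$. Choose $w$ in the affine Weyl group such that $w(\delta-\alpha_j)$ is a simple root $\alpha_{j'}$. Then $h_{j',r}1_{w\lambda}=0$. By (2.4.1) this gives $\sum_{i\in\hat I}c_i(q^r)h_{i,r}1_\lambda=0$. Here the $c_i$ are integral Laurent polynomials with $\sum c_i(1)\alpha_i=\delta-\alpha_j$. Thus $c_0(q^r)\ne0$. ∎

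Now apply the facts recalled above to $\mathbf U^h$, in its own Drinfeld presentation. The algebra $1_\lambda\mathbf U^h1_\lambda$ is commutative. It is generated by the coefficients $Z_{i,1},\dots,Z_{i,\lambda_i}$ of the Drinfeld polynomials ($i\in I$) and by the inverse of $Z=\prod_iZ_{i,\lambda_i}$. We take for $Z_{i,k}$ the imaginary root vector of degree $-k\delta$ of [BCP], which is a polynomial in the $f_{j,0}$. The series $\sum_kZ_{i,k}z^k$ is multiplicative on tensor products of vectors of highest weight [D].

**2.5. Proposition.** *(i) Every simple bounded module has a highest weight.*

*(ii) We have $\mathbf A_\lambda=\bigcup_n\mathbf A_\lambda^+Z^{-n}$.*

*Proof.* Let $\lambda$ be dominant and of maximal length in $\Pi$. Lemma 2.4 applies to $\mathbf U_\Pi1_\lambda$ at every weight of $W\lambda$. Let $\beta$ be a regular dominant element of the root lattice of $\mathfrak g$. Let $t$ be the translation with $t^{-1}\gamma=\gamma+(\gamma,\beta)\delta$, and repeat a reduced word $j_1,\dots,j_N$ of $t$ periodically.

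The roots $s_{j_1}\cdots s_{j_{n-1}}\alpha_{j_n}$ have negative finite part. So we may put $v_0=1_\lambda$ and obtain $v_n$, of weight $s_{j_n}\cdots s_{j_1}\lambda$, by applying a power of $e_{j_n,0}$ to $v_{n-1}$. The series $e_{j_n}(z)$ kills $v_n$. Hence $F_n=\mathbf U^-\mathbf U^0v_n$ is stable under $e_{j_n}(z)$ and contains $F_{n-1}$. Every node occurs in the word, so $\bigcup F_n=\mathbf U_\Pi1_\lambda$. Moreover $F_{nN}=F_0v_N^n$ and $v_N\in1_\lambda\mathbf U^h1_\lambda$. This proves (ii).

Grade the module by affine weights. The weights of $F_n$ lie below that of $v_n$, and they form an $s_{j_n}$-stable set. Descend from $F_{nN}$ to $F_0$. We find that every affine weight $\lambda-\gamma$ of $F_0$ satisfies $t^{-n}\gamma\ge0$ for all $n$. Hence $(\gamma,\beta)\geq0$. The spaces $F_{nN}$ and $F_0$ have the same weights in $P$, and $\beta$ is arbitrary. So all weights of $\mathbf U_\Pi1_\lambda$ are $\le\lambda$. A simple module with set of weights $\Pi$ is a quotient of $\mathbf U_\Pi1_\lambda$, whence (i). ∎

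**2.6.** Let $L\subset\mathbf W_\lambda$ be the $R$-span of the vectors obtained from $1_\lambda$ by applying products of the $f_{j,r}$ ($j\in\hat I$, $r\ge0$) and the $h_{i,r}$ ($i\in I$, $r\ge1$). The $\mathbb C$-span of $L_\lambda$ is a subalgebra $\mathbf A_\lambda^{++}$. It is bigraded by the number of factors $f_0$ and by the sum of the indices $r$.

Let $\lambda$ be singular, and let $y\in\mathbf A^{++}_\lambda$ be the product of all the variables which lemma 2.4 attaches to the nodes of $I$. It is invertible in $\mathbf A_\lambda$. By corollary 2.4,
$$\text{for every }a\in\mathbf A^+_\lambda\text{ we have }\varsigma^n(a)\,y^n\in\mathbf A_\lambda^{++}\text{ for large }n.\tag{2.6.1}$$

**Proposition.** *If $\lambda$ is singular, the bigraded dimension of $\mathbf A^{++}_\lambda$ is at most that of $\bigotimes_{i\in I}\mathrm{Sym}^{\lambda_i}\mathbb C[X,Y]$.*

*Proof.* The homogeneous components of $L$ are finitely generated over $R$. So it suffices to bound the $\lambda$-weight space of $\bar L=L\otimes_R\mathbb C$, where $q\mapsto1$.

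By (2.1.3), $L$ is stable under the $e_{i,r}$ with $i\in I$ and $r\ge0$. Let $\mathfrak s$ be the Lie algebra with generators $e_{j,r},f_{j,r},h_{j,r}$ ($j\in\hat I$, $r\ge0$) and the classical limits of our relations, without the condition on the central charge. It is a central extension of $\mathfrak g[X^{\pm1},Y]$, see [MRY] and [GRW, §4]. As for Kac–Moody algebras, each of its two halves is defined by the relations among its own generators. Hence $\bar L$ is a module over the subalgebra $\mathfrak p\subset\mathfrak s$ generated by the $e_{i,r}$, $i\in I$, and all the $f_{j,r}$. This is a perfect central extension of $\mathfrak g[X,Y]$, and $1_\lambda$ generates $\bar L$.

Choose $j\in I$ with $\lambda_j=0$. By [Ka], the centre of $\mathfrak p$ lies in the subalgebra generated by the root spaces of finite weight $\pm\alpha_j$. These kill $1_\lambda$, because $\lambda\pm\alpha_j$ are not weights. So $\bar L$ is a quotient of the global Weyl module of $\mathfrak g[X,Y]$. The $\lambda$-weight space of that module is $\bigotimes_i\mathrm{Sym}^{\lambda_i}\mathbb C[X,Y]$, by [FL] and [CFK]. ∎

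## 3. The three tubes.

**3.1.** A node of $I$ is *special* if it is an end or the centre of the star. For an end $i$, let $p_i$ be the number of nodes from $i$ to the centre, both included. For the centre put $p_i=1$. The three ends give $(2,2,n-2)$ in type $D_n$ and $(2,3,n-3)$ in type $E_n$.

Orient the tree $\hat I$ so that every node is a sink or a source, and $0$ is a sink. Put $\epsilon_j=0$ for sinks and $\epsilon_j=1$ for sources. Let $\langle\,,\rangle$ be the Euler form. Let $\tau$ denote both the Coxeter functor and the Coxeter element; it reflects first at the sinks and then at the sources. The defect is the weight $\partial=\langle-,\delta\rangle$. The following facts are classical [DR].

(a) We have $\partial(\alpha_j)=(-1)^{\epsilon_j}\delta_j$ and $\langle\gamma,\tau\rho\rangle=-\langle\rho,\gamma\rangle$.

(b) The dimension vectors of the simple regular representations can be written $\rho_{i,k}$, with $i$ special and $k\in\mathbb Z/p_i$, so that
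$$\tau\rho_{i,k}=\rho_{i,k+1},\qquad\sum_k\rho_{i,k}=\delta,\qquad\langle\rho_{i',k'},\rho_{i,k}\rangle=\delta_{ii'}(\delta_{k',k}-\delta_{k'+1,k}).$$
The centre accounts for the homogeneous representations. The $\rho_{i,k}$ with $i$ an end are the simple roots of the system of real roots of defect zero.

(c) A proper non-zero subrepresentation of a simple regular representation is preprojective. It has positive defect, and it is killed by $\tau^N$ for an $N$ which depends only on the quiver.

**3.2.** Put $\mu_{i,k}=\langle-,\rho_{i,k}\rangle$. These weights span $P\otimes\mathbb Q$. In $P$ we have $\sum_k\mu_{i,k}=\partial$ and $\mu_{i,k}-\mu_{i,k+1}=\rho_{i,k}$.

Since $\delta_0=1$, we may number each tube so that only $\rho_{i,p_i}$ involves the node $0$. By (b), the Gram matrix of
$$\Delta'=\{\alpha_0\}\cup\{\rho_{i,k}: i\text{ an end},\ 1\le k<p_i\}$$
is the Cartan matrix of $\mathfrak g$, with centre $\alpha_0$ and ends $\rho_{i,1}$. So $\Delta'$ is a base of the root system of $\mathfrak g$. Its fundamental weights at the special nodes are the $\mu_{i,1}$. We may relabel tubes of equal period so that the element of $W$ which takes the standard base to $\Delta'$ takes $\varpi_i$ to $\mu_{i,1}$. The defect of a root is its coefficient on $\alpha_0$ in the base $\Delta'$.

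**3.3.** For a weight $\nu$ and an element $\rho$ of the root lattice put
$$[\nu]=(\nu_j\mathbf q^{\epsilon_j})_j,\qquad\{\rho\}=(\rho_j\mathbf q^{1+\epsilon_j})_j.$$
Let $B_\tau$ be the product of the $B_j$, with the sinks applied first. A direct computation gives
$$B_\tau[\nu]=\mathbf q^2[\tau\nu],\qquad[\mu_{i,k}]-\mathbf q^2[\mu_{i,k+1}]=C(\mathbf q)\{\rho_{i,k}\}.\tag{3.3.1}$$

## 4. Construction of the fundamental modules.

Fix a simple regular representation $E$, and put $\nu=\langle-,\dim E\rangle$.

**4.1.** Define spaces $E_{j,s}$, for $s\equiv1+\epsilon_j$ mod 2, by requiring that the layers $s=2n+1,\,2n+2$ form $\tau^nE$. The reflection functors give exact sequences
$$0\to E_{j,s+1}\to\bigoplus_{i\sim j}E_{i,s}\to E_{j,s-1}\to0.\tag{4.1.1}$$
For a source $j$ we have $\dim E_{j,0}=-\nu_j$.

Let $\mathrm{Gr}(\mathbf v)$ be the variety of families of subspaces $V_{j,s}\subset E_{j,s}$, $s\geq1$, which have dimension $\mathbf v$ and are stable under the maps between the layers $s\ge1$. We assume that the total dimension $|\mathbf v|$ is finite. Put $\gamma(\mathbf v)=\sum v_{j,s}\alpha_j$.

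**Lemma.** *Consider the $\mathbf v$ with $\mathrm{Gr}(\mathbf v)\neq\emptyset$.*

*(i) Modulo $\delta$, the $\gamma(\mathbf v)$ take finitely many values. For all but finitely many $\mathbf v$, the layers $1$ and $2$ of $V$ are those of $E$.*

*(ii) We have $\partial(\gamma(\mathbf v))\ge0$. Equality holds only if $V$ consists of the full layers $1,\dots,2n$, for some $n$.*

*Proof.* The layers $2n+1,\,2n+2$ of $V$ form a subrepresentation $V^{(n)}\subset\tau^nE$. By (4.1.1) we have $V^{(n+1)}\subset\tau V^{(n)}$. If $V^{(n)}\ne\tau^nE$, then $V^{(n+N)}=0$ by 3.1 (c). So at most $N$ of the $V^{(n)}$ are neither zero nor full, and these have positive defect. Both claims follow. ∎

**4.2.** Let $\mathfrak M(\mathbf v)$ be the graded quiver variety with framing $(E_{j,1})_j$. It classifies graded spaces $V_{j,s}$, $s\ge1$, with injections
$$V_{j,1}\to E_{j,1},\qquad V_{j,s+1}\to\bigoplus_{i\sim j}V_{i,s},$$
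such that the composite $V_{j,s+1}\to V_{j,s-1}$ vanishes for $s\ge2$. It is smooth and projective, of dimension
$$\sum_jv_{j,1}\dim E_{j,1}+\sum_{j,s}v_{j,s+1}\sum_{i\sim j}v_{i,s}-\sum_{j,s}v_{j,s}(v_{j,s}+v_{j,s+2}).$$

By Nakajima [N, §13], the space $H=\bigoplus_{\mathbf v}H_*(\mathfrak M(\mathbf v),\mathbb C)$ carries operators satisfying all the relations of 2.1 except $\prod K_j^{\delta_j}=1$. The series $\psi_j^\pm$ act by the expansions of $\psi_j^m$, where
$$m=(\dim E_{j,1})_j-C(\mathbf q)n,\qquad n_j=\sum_s\sum_\xi(q^se^\xi),$$
and $\xi$ runs over the Chern roots of $V_{j,s}$. By (2.2.1), on each vector the series $e_j(z)$ and $f_j(z)$ are killed by polynomials whose roots are among the $q^s$, $s\ge1$.

The composite $V_{j,2}\to\bigoplus V_{i,1}\to\bigoplus E_{i,1}\to E_{j,0}$ defines a section of the bundle
$$\mathcal E=\bigoplus_{j\text{ source}}\mathrm{Hom}(V_{j,2},E_{j,0}).$$
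By (4.1.1) and induction on $s$, its zero locus is $\mathrm{Gr}(\mathbf v)$. Put
$$N_{\mathbf v}=c_{\rm top}(\mathcal E)\cap H_*(\mathfrak M(\mathbf v)).$$
Every class in $N_{\mathbf v}$ is pushed forward from $\mathrm{Gr}(\mathbf v)$.

Suppose that $\mathbf v$ consists of the full layers $1,\dots,2n$. Then $\mathrm{Gr}(\mathbf v)$ is one point, and (4.1.1) gives $\dim\mathfrak M(\mathbf v)=\operatorname{rank}\mathcal E$. An isolated zero has positive multiplicity. So in this case $N_{\mathbf v}$ is the line spanned by the class of that point.

**4.3. Theorem.** *If $i$ is special, then $\mathbf A_{\varpi_i}\ne0$, and $\mathcal M(\mu_{i,k})=\{(b)[\mu_{i,k}]: b\in\mathbb C^\times\}$ for all $k$.*

*Proof.* Take $\dim E=\rho_{i,k}$, so that $\nu=\mu_{i,k}$. Put $g_j=1$ for a sink. For a source put
$$g_j(z)=\theta(z/q)^{\nu_j}=\Big(\frac{z-q^2}{q(z-1)}\Big)^{-\nu_j}.$$
Define $f'_j(z)=g_j(z)f_j(z)$ and $\psi_j'=g_j\psi_j$ on $H$.

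We first show that $N=\bigoplus N_{\mathbf v}$ is stable under $e$, $f'$ and $\psi'$. Up to an invertible class, $c_{\rm top}(\mathcal E)$ equals
$$\Theta=\prod_{j\text{ source}}\ \prod_{c\in n_j}(c-q^2)^{-\nu_j}.$$
For a source $j$, (2.2.1) gives
$$\Theta f_j(z)=(z-q^2)^{-\nu_j}f_j(z)\Theta,\qquad e_j(z)\Theta=(z-q^2)^{-\nu_j}\Theta e_j(z).$$
For a sink, $\Theta$ commutes with both series. Since $N$ is the image of $\Theta$, it is stable.

The new operators inherit all the relations except (2.1.3). That relation holds on $N_{\mathbf v}$ if each $g_j\psi_j$ is regular at $z=1$ there. For a source $j$, the only factors of $\psi_j$ which vanish or have a pole at $z=1$ come from the layers $1$ and $2$. If these layers are full, they are trivial bundles on $\mathrm{Gr}(\mathbf v)$. On $N_{\mathbf v}$ their factors then multiply to $\theta(z/q)^{-\nu_j}$, which cancels $g_j$. By lemma 4.1 (i), relation (2.1.3) thus holds on all but finitely many $N_{\mathbf v}$.

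The space $N_{\mathbf v}$ now has weight $\nu-\gamma(\mathbf v)\in P$, and each generator changes $|\mathbf v|$ by at most one. Therefore
$$\hat N=\prod_{\mathbf v}N_{\mathbf v}\Big/\bigoplus_{\mathbf v}N_{\mathbf v}$$
is a $\mathbf U$-module. It is bounded by lemma 4.1 (i), and $\hat N_\nu\ne0$ by 4.2.

Let $S$ be a simple subquotient of $\hat N$ with $S_\nu\ne0$. By 2.5 it has a highest weight. The $\Delta'$-dominant conjugate of that weight has the form $\nu-\gamma(\mathbf v)$ with $\partial(\gamma(\mathbf v))\le0$. By lemma 4.1 (ii) it is some $\tau^n\nu$. So the highest weight is $\varpi_i$, and $\mathbf A_{\varpi_i}\ne0$.

Finally, every $N_{\mathbf v}\ne0$ of weight $\nu$ is a line, with monomial $\mathbf q^{2n}[\nu]$ by (3.3.1). Hence $\mathbf U^0$ acts on $S_\nu$ through the ring of functions on the orbit $\{(b)[\nu]\}$. So this orbit meets $\mathcal M(\nu)$, and corollary 2.4 finishes the proof. ∎

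## 5. The weights which do not occur.

**5.1.** Let $\lambda$ be dominant with $\mathbf A_\lambda\neq0$. Let $\mathcal K\subset P$ be the cone of weights which are non-negative on all roots of positive defect. It contains the $\Delta'$-dominant weights and the $\mu_{i,k}$. It is stable under $\tau$ and under the reflections in roots of defect zero.

Let $\mu\in\mathcal K\cap W\lambda$ and $m\in\mathcal M(\mu)$. Write $m=\sum_b(b)[\nu_b]$ with $\nu_b\in\mathbb Z^{\hat I}$. The powers of $B_\tau$ are transports on $\mathcal M(\mu)$. By (2.4.2) and (3.3.1), we get $(-1)^{\epsilon_j}\nu_b(\tau^n\alpha_j)\geq0$ for all $n\in\mathbb Z$. Some power of $\tau$ adds a non-zero multiple of $\delta$ to $\alpha_j$. Hence $\nu_b(\delta)=0$.

Fix an end $i$, and drop it from the notation $p_i,\rho_{i,k},\mu_{i,k}$. For $k\in\mathbb Z/p$ define the divisor
$$d_k(m)=\sum_b\nu_b(\rho_k)\,(b).$$
It has degree $\mu(\rho_k)$, and $\sum_kd_k=0$.

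**Lemma.** *Suppose that $\mu(\rho_k)\ge0$. Then $d_k(m)$ is effective, and*
$$m-d_k(m)\big([\mu_k]-\mathbf q^2[\mu_{k+1}]\big)\in\mathcal M(s_{\rho_k}\mu).$$

*Proof.* The walls of defect zero cut out a convex region containing the fundamental alcove, and $\rho_k$ is one of its walls. So there is a gallery, crossing only walls of non-zero defect, to an alcove having the wall $\rho_k$. It gives a word $w$ such that $w\rho_k$ is a simple root $\alpha_j$. On each root crossed, the elements of $\mathcal K$ have the sign of the defect or vanish. So the transport along this word is one linear map $B$, the same for all weights in $\mathcal K$.

Put $\pi(m)=(Bm)_j$. By (2.4.2), $\pi(m)$ is effective, and $B^{-1}B_jB(m)$ lies in $\mathcal M(s_{\rho_k}\mu)$. This monomial equals $m-\pi(m)m^0$, for a fixed monomial $m^0$.

We compute $\pi$ and $m^0$ on the monomials of theorem 4.3. By (2.4.2), $\pi[\mu_k]$ is a single point. Also $\pi$ vanishes on each $[\mu_{i',k'}]$ with $\mu_{i',k'}(\rho_k)=0$, and in particular on $[\partial]$. Rescale $\pi$ and $m^0$ so that $\pi[\mu_k]=1$. Then $\pi[\mu_{k+1}]=-1$, and $\pi(m)=d_k(m)$ by linearity.

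By theorem 4.3 we have $[\mu_k]-m^0=(b)[\mu_{k+1}]$ for some $b$. Since $B_j$ multiplies the $j$-th component by $-\mathbf q^2$, we get $b=q^2$. ∎

**5.2. Theorem.** *If $\mathbf A_\lambda\ne0$, then $\lambda_j=0$ for every node $j\in I$ which is not special.*

*Proof.* Let $\mu$ be the $\Delta'$-dominant conjugate of $\lambda$, and take $m\in\mathcal M(\mu)$. Fix an end with $p\ge3$. The divisors $d_1,\dots,d_{p-1}$ are effective, and we must show that $d_2=\dots=d_{p-1}=0$.

The move of lemma 5.1 at $k$ acts by
$$(d_{k-1},d_k,d_{k+1})\mapsto(d_{k-1}+d_k,\ -\mathbf q^2d_k,\ d_{k+1}+\mathbf q^2d_k).$$
Apply the moves at $k=1,2,\dots,p-1$ in turn, and then raise the indices by one. Since $d_p=-\sum_{k<p}d_k$, this leaves $d_2,\dots,d_{p-1}$ unchanged and replaces $d_1$ by
$$\mathbf s\,d_1+G,\qquad\text{where}\quad\mathbf s=\mathbf q^{2p-2},\quad G=\sum_{k=2}^{p-1}(\mathbf q^{2(p-k)}-1)d_k.$$
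The degrees are unchanged, so we may iterate. Thus $\mathbf s^nd_1+(1+\mathbf s+\dots+\mathbf s^{n-1})G$ is effective for all $n$.

Suppose that $d_2+\dots+d_{p-1}\neq0$. Choose $b$ in its support such that no $bq^{-r}$, $r>0$, is in the support. For large $n$ the divisor above has a negative coefficient at $b$. This is a contradiction. ∎

## 6. Construction of the duality.

**6.1.** Let $i$ be special and put $x_i=q^{2p_i}$. Let $m^i\in\mathcal M(\varpi_i)$ be the monomial whose $i$-th component is $(1)$. By 3.2 and 4.3, a single transport $B$, which uses only nodes of $I$, takes each $m^i$ to a shift of $[\mu_{i,1}]$. By (3.3.1),
$$(1-\mathbf q^{2p_i})[\mu_{i,1}]=C(\mathbf q)\,n^i,\qquad n^i=\sum_{k=1}^{p_i}\mathbf q^{2k-2}\{\rho_{i,k}\}.\tag{6.1.1}$$

**Proposition.** *The algebra $\mathbf A_{\varpi_i}$ is the quantum torus with generators $X=Z_{i,1}$, $Y=h_{i,1}$ and relation $YX=x_iXY$.*

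*Proof.* The elements $X$ and $Y$ are invertible in a non-zero algebra. By 2.6, the homogeneous components of $\mathbf A^{++}_{\varpi_i}$ have dimension at most one. So they are spanned by the $X^nY^r$. Hence $YX=xXY$ for some $x$, and $\varsigma(X)$ is a multiple of some $XY^r$. By (2.6.1) and 2.5 (ii), $\mathbf A_{\varpi_i}$ is a quantum torus.

Apply remark 2.2 to the action of $X$ on $\mathbf W_{\varpi_i}/\mathbf W_{\varpi_i}(Y-1)$. We get $(1-(x))m^i=C(\mathbf q)n$ with $\deg n_0=1$. Transport this identity by $B$, which does not change $n_0$, and compare it with (6.1.1). We find that $(1-\mathbf q^{2p_i})n_0$ is a shift of $(1-(x))n^i_0$. Taking the product of the points of each divisor gives $x=x_i$. ∎

For $u\in\mathbb C^\times$ put $\mathbf V_i(u)=\mathbf W_{\varpi_i}/\mathbf W_{\varpi_i}(Y-u)$. This module replaces the vector representation. Its highest weight space has the basis $X^n$, $n\in\mathbb Z$, and $X^n$ has the monomial $(ux_i^n)m^i$. The module $\mathbf V_i(u)$ is obtained from $\mathbf V_i(1)$ by rescaling $z$. Right multiplication by $X$ gives an isomorphism $\mathbf V_i(ux_i)\to\mathbf V_i(u)$.

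**Lemma.** *$\mathbf V_i(u)$ is a sum of finite dimensional $\mathbf U^0$-stable subspaces $F$ with the following property. On $F$, the $\psi_j^\pm$ are the expansions of a rational function with poles in $uq^{\mathbb Z}$, and the $e_j(z)$, $f_j(z)$ are killed by a polynomial $Q(z)$ with roots in $uq^{\mathbb Z}$.*

*Proof.* The generator spans such a subspace, by the theory in rank one. If $F$ is such a subspace, so is $F'=\sum_rf_{j,r}F$. Indeed, $F'$ is finite dimensional, and (2.1.1) gives the claim on the $\psi$'s. By (2.1.2), $Q(z)Q(q^{a_{jj'}}z)$ kills $f_{j'}(z)$ on $F'$. The claim on $e_{j'}(z)$ follows from (2.1.3). The same argument applies to $\sum_re_{j,r}F$. ∎

**6.2.** Let $\lambda=\varpi_{i_1}+\dots+\varpi_{i_l}$, where all the $i_a$ are special. We call $i_a$ the *type* of $a$. Drinfeld's coproduct is
$$e_j(z)\mapsto e_j(z)\otimes1+\psi^+_j(z)\otimes e_j(z),\qquad f_j(z)\mapsto f_j(z)\otimes\psi^-_j(z)+1\otimes f_j(z),\qquad\psi_j^\pm\mapsto\psi_j^\pm\otimes\psi_j^\pm.$$
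It defines an action of $\mathbf U$ on $\mathbf V_{i_1}(u_1)\otimes\dots\otimes\mathbf V_{i_l}(u_l)$ by formal series in the ratios $u_a/u_{a+1}$, see [H1]. By lemma 6.1 the matrix coefficients are rational in $u$, and regular when the cosets $u_aq^{\mathbb Z}$ are distinct. We obtain a module with highest weight $\lambda$. In particular
$$\mathbf A_\lambda\neq0.\tag{6.2.1}$$

The highest weight space has a basis $|n\rangle$, $n\in\mathbb Z^l$. If $a\in\mathbf A_\lambda$ and $a|0\rangle=\sum_nc_n(u)|n\rangle$, put
$$\iota(a)=\sum_nc_n(Y)\,\Gamma^n,$$
where $\Gamma_a$ multiplies $Y_a$ by $x_{i_a}$. The isomorphisms $\mathbf V_i(ux_i)\simeq\mathbf V_i(u)$ show that $\iota$ is an anti-homomorphism. For $i\in I$, $\iota(h_{i,r})$ is the $r$-th power sum of the variables of type $i$.

Remark 2.2 shows that $\varsigma$ multiplies a matrix coefficient by the product of the points of the corresponding divisors. Hence, on $\mathbf A_\lambda^+$,
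$$\iota\circ\varsigma=\varsigma'\circ\iota,\qquad\varsigma'(\Gamma_a)=c_{i_a}Y_a^{|\delta|}\,\Gamma_a,\quad\varsigma'(Y_a)=Y_a,\tag{6.2.2}$$
where $|\delta|=\sum\delta_j$ and the $c_i$ are non-zero constants.

**Lemma.** *With $a$ and $a'$ running over the indices of type $i$, we have*
$$\iota(Z_{i,1})=\sum_a\ \prod_{a'>a}q^{-2}\,\kappa\Big(\frac{Y_a}{Y_{a'}}\Big)\,\kappa\Big(\frac{Y_{a'}}{x_iY_a}\Big)\ \Gamma_a.$$

*Proof.* The element $Z_{i,1}$ has degree $-\delta$, and each tensor factor must return to its highest weight. So all the $f$'s act on a single factor $a$. There they give $X$ if $a$ has type $i$, and $0$ otherwise. By remark 2.2, each factor $a'>a$ contributes
$$\varphi=\prod_{j,c}\psi^m_j(c)^{n_j(c)},\qquad\text{where}\quad m=(u_{a'})m^{i_{a'}},\quad C(\mathbf q)n=(u_a)(1-(x_i))m^i.$$

This number depends only on the divisor $\sum_j\bar n_jm_j$, where the bar sends $(b)$ to $(b^{-1})$. That divisor is unchanged when $B_j$ is applied to both $m$ and $C(\mathbf q)n$. Indeed, it changes by $\overline{(Cn)_j}\,m_j$ times $-\mathbf q-\mathbf q^{-1}+C_{jj}(\mathbf q)=0$. So we may compute after the transport $B$.

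By (6.1.1),
$$\varphi=\prod_{k=1}^{p_i}\theta(q^{2k-1}u)^{\mu_{i_{a'},1}(\rho_{i,k})},$$
where $u$ is a constant multiple of $u_a/u_{a'}$, and $u=u_a/u_{a'}$ if the types agree. By 3.1 (b), $\varphi=1$ if the types differ. Otherwise
$$\varphi=\frac{\theta(qu)}{\theta(x_iu/q)}=q^{-2}\,\kappa(u)\,\kappa\Big(\frac1{x_iu}\Big).\qquad∎$$

**6.3.** Put
$$g_a=\prod_{a'<a}\kappa\Big(\frac{Y_a}{Y_{a'}}\Big)\prod_{a'>a}q^2\,\kappa\Big(\frac{Y_{a'}}{x_{i_a}Y_a}\Big)^{-1},$$
where $a'$ has the type of $a$. The operators $g_a\Gamma_a$ commute with each other. So $\Gamma_a\mapsto g_a\Gamma_a$ is an automorphism of the algebra of difference operators, and it commutes with $\varsigma'$. Let $\jmath$ be the composite of $\iota$ with this automorphism. Let $\mathrm M_{i,k}$ be the Macdonald operators in the variables of type $i$. Lemma 6.2 says that $\jmath(Z_{i,1})=\mathrm M_{i,1}$.

**Lemma.** *We have $\jmath(Z_{i,k})=\mathrm M_{i,k}$ for all $k$.*

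*Proof.* The coefficients of both operators are power series in the ratios $Y_a/Y_{a+1}$. On zero modes, the constant term of Drinfeld's coproduct is the Drinfeld–Jimbo coproduct of $\mathbf U^h$. By the multiplicativity recalled in 2.4, the constant term of $\iota(Z_{i,k})$ is the $k$-th elementary symmetric function of the $\Gamma_a$ of type $i$.

The constant term of $g_a$ is $q^{2r_a}$, where $r_a$ is the number of $a'<a$ of the same type. The constant term of $\mathrm M_{i,k}$ is the $k$-th elementary symmetric function of the $q^{2r_a}\Gamma_a$. So $\jmath(Z_{i,k})-\mathrm M_{i,k}$ has no constant term.

This difference commutes with $\sum_{i'}\mathrm M_{i',1}$. If it were non-zero, a term $Y^\nu c(\Gamma)$ of lowest order would commute with $\sum_aq^{2r_a}\Gamma_a$. This is impossible for $\nu\ne0$. ∎

**6.4. Theorem.** *Let $\lambda$ be singular and supported on the special nodes. Then $\jmath$ is an anti-isomorphism from $\mathbf A_\lambda$ onto*
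$$\mathbf S_\lambda=\bigotimes_{i\text{ special}}\mathbf S_{\lambda_i}(q^{2p_i}).$$

*Proof.* The $Z_{i,k}$, and the $h_{i,r}$ with $i\in I$ and $r\ge1$, lie in $\mathbf A^{++}_\lambda$. By lemma 6.3, $\jmath(\mathbf A_\lambda^{++})$ therefore contains the tensor product $\mathbf S_\lambda^{++}$ of the algebras $\mathbf S^{++}$. By 1.2 and 2.6, in each bidegree $\dim\mathbf A^{++}_\lambda\le\dim\mathbf S_\lambda^{++}$. So $\jmath$ maps $\mathbf A^{++}_\lambda$ bijectively onto $\mathbf S_\lambda^{++}$.

The automorphism $\varsigma'$ preserves $\mathbf S_\lambda$, by 1.1. So (2.6.1) and (6.2.2) show that $\jmath$ embeds $\mathbf A^+_\lambda$ in $\mathbf S_\lambda$. The element $\jmath(Z)=\prod_i\mathrm M_{i,\lambda_i}$ is invertible in $\mathbf S_\lambda$. By 2.5 (ii), $\jmath$ thus embeds $\mathbf A_\lambda$ in $\mathbf S_\lambda$. Its image contains the generators given in lemma 1.2. ∎

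## 7. Conclusion.

Let $\mathcal C_{\le\lambda}$ be the category of bounded modules whose weights are all $\le\lambda$. Let $\mathcal C_{<\lambda}$ be the Serre subcategory of modules with $M_\lambda=0$.

**7.1. Theorem.** *Let $\mathfrak g$ be of type $D_n$ $(n\geq4)$, $E_6$, $E_7$ or $E_8$, and let $q$ be transcendental.*

*(i) Every simple bounded $\mathbf U$-module has a highest weight. A dominant weight $\lambda$ occurs if and only if it is supported on the three ends and the centre of the Dynkin diagram.*

*(ii) Let $\lambda$ be such a weight. In type $D_4$ assume that some $\lambda_i$, $i\in I$, is zero. Then $\mathrm{End}_{\mathbf U}(\mathbf W_\lambda)=\mathbf S_\lambda$. The functor*
$$M\mapsto M\otimes_{\mathbf S_\lambda}\mathbf W_\lambda$$
*from right $\mathbf S_\lambda$-modules to left $\mathbf U$-modules is fully faithful. It induces an equivalence onto $\mathcal C_{\le\lambda}/\mathcal C_{<\lambda}$, whose inverse takes the $\lambda$-weight space.*

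*(iii) For $\lambda$ as in (ii), the simple bounded modules with highest weight $\lambda$ are in bijection with the simple right modules over $\bigotimes_i\mathbf S_{\lambda_i}(q^{2p_i})$.*

*Proof.* Part (i) follows from 2.5, 5.2 and (6.2.1). Outside type $D_4$ some node is not special, so $\lambda$ is singular. Theorem 6.4 then gives $\mathrm{End}_{\mathbf U}(\mathbf W_\lambda)=\mathbf A_\lambda^{\rm op}=\mathbf S_\lambda$. The category $\mathcal C_{\le\lambda}$ is the category of $\mathbf U_\lambda$-modules. The remaining claims hold for any idempotent in any ring, and we apply them to $1_\lambda\in\mathbf U_\lambda$. ∎

**7.2. Remarks.** (i) If $\lambda$ is minuscule, then $\mathcal C_{<\lambda}=0$, and the functor is an equivalence onto $\mathcal C_{\le\lambda}$. The parameter is $q^{2n-4}$ for the vector weight of $D_n$ and $q^4$ for its spin weights. It is $q^6$ in type $E_6$ and $q^8$ in type $E_7$.

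(ii) The highest root is the highest weight of a bounded module in types $D_4$, $E_6$, $E_7$ and $E_8$, with parameters $q^2$, $q^4$, $q^6$ and $q^{10}$. It is not one in type $D_n$, $n\geq5$.

## References

[BCP] J. Beck, V. Chari, A. Pressley, An algebraic characterization of the affine canonical basis. *Duke Math. J.* **99** (1999).

[BN] J. Beck, H. Nakajima, Crystal bases and two-sided cells of quantum affine algebras. *Duke Math. J.* **123** (2004).

[C] I. Cherednik, *Double affine Hecke algebras.* London Math. Soc. Lecture Notes **319** (2005).

[Ch] V. Chari, Braid group actions and tensor products. *Int. Math. Res. Not.* (2002).

[CFK] V. Chari, G. Fourier, T. Khandai, A categorical approach to Weyl modules. *Transform. Groups* **15** (2010).

[CP] V. Chari, A. Pressley, Weyl modules for classical and quantum affine algebras. *Represent. Theory* **5** (2001).

[D] I. Damiani, La $R$-matrice pour les algèbres quantiques de type affine non tordu. *Ann. Sci. École Norm. Sup.* **31** (1998).

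[DR] V. Dlab, C. M. Ringel, Indecomposable representations of graphs and algebras. *Mem. Amer. Math. Soc.* **173** (1976).

[FFJMM] B. Feigin, E. Feigin, M. Jimbo, T. Miwa, E. Mukhin, Quantum continuous $\mathfrak{gl}_\infty$: semiinfinite construction of representations. *Kyoto J. Math.* **51** (2011).

[FL] B. Feigin, S. Loktev, Multi-dimensional Weyl modules and symmetric functions. *Comm. Math. Phys.* **251** (2004).

[GKV] V. Ginzburg, M. Kapranov, E. Vasserot, Langlands reciprocity for algebraic surfaces. *Math. Res. Lett.* **2** (1995).

[GRW] N. Guay, V. Regelskis, C. Wendlandt, Vertex representations for Yangians of Kac–Moody algebras. arXiv:1804.04081.

[H1] D. Hernandez, Representations of quantum affinizations and fusion product. *Transform. Groups* **10** (2005).

[H2] D. Hernandez, Quantum toroidal algebras and their representations. *Selecta Math.* **14** (2009).

[HJ] D. Hernandez, M. Jimbo, Asymptotic representations and Drinfeld rational fractions. *Compos. Math.* **148** (2012).

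[K] M. Kashiwara, On level-zero representations of quantized affine algebras. *Duke Math. J.* **112** (2002).

[Ka] C. Kassel, Kähler differentials and coverings of complex simple Lie algebras extended over a commutative algebra. *J. Pure Appl. Algebra* **34** (1984).

[M] M. Mansuy, Quantum extremal loop weight modules and monomial crystals. *Pacific J. Math.* **267** (2014).

[MRY] R. Moody, S. Eswara Rao, T. Yokonuma, Toroidal Lie algebras and vertex representations. *Geom. Dedicata* **35** (1990).

[N] H. Nakajima, Quiver varieties and finite dimensional representations of quantum affine algebras. *J. Amer. Math. Soc.* **14** (2001).

[Ne] A. Neguț, Category $\mathcal O$ for quantum loop algebras. arXiv:2501.00724.

[SV] O. Schiffmann, E. Vasserot, The elliptic Hall algebra, Cherednik Hecke algebras and Macdonald polynomials. *Compos. Math.* **147** (2011).

[VV] M. Varagnolo, E. Vasserot, Schur duality in the toroidal setting. *Comm. Math. Phys.* **182** (1996).
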